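\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BZ}{\mathbb Z}\nc{\Gm}{\mathbb G_m}
\nc{\bM}{\mathbf M}\nc{\bN}{\mathbf N}\nc{\bV}{\mathbf V}\nc{\bW}{\mathbf W}
\nc{\CA}{\mathcal A}\nc{\CF}{\mathcal F}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}
\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}
\nc{\CS}{\mathcal S}\nc{\CW}{\mathcal W}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fl}{\mathfrak l}\nc{\fq}{\mathfrak q}
\nc{\ft}{\mathfrak t}\nc{\fu}{\mathfrak u}\nc{\gv}{\mathfrak g^\vee}
\nc{\Gr}{\on{Gr}}\nc{\Hom}{\on{Hom}}\nc{\Sym}{\on{Sym}}\nc{\Spec}{\on{Spec}}
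\nc{\SL}{\on{SL}}\nc{\SO}{\on{SO}}\nc{\Sp}{\on{Sp}}\nc{\WInd}{\on{WInd}}
\nc{\rk}{\on{rk}}\nc{\tr}{\on{tr}}\nc{\modu}{\text{-}\mathrm{mod}}
\nc{\tslash}{/\!\!/\!\!/}\nc{\hG}{\widehat G}\nc{\hH}{\widehat H}

\begin{document}

\title[$S$-duals of symplectic representations]
{$S$-duals of symplectic representations are Whittaker inductions of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman, Dhillon, Finkelberg, Raskin and Travkin attach an $S$-dual scheme $\bM^\vee$ to every
anomaly free symplectic representation $\bM$ of a connected reductive group $G$. We describe its
structure for arbitrary $\bM$, with no polarization and no multiplicity one hypothesis. We prove
that $\bM^\vee$ is the Whittaker induction of a Poisson cone from a reductive subgroup
$G^\vee_\bM\subset G^\vee$ commuting with an $\SL(2)$. This is the shape predicted by Gaiotto and
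Witten. The $\SL(2)$ is read off from the generic stabilizer of $\bM$, and $G^\vee_\bM$ from the
weights of $\bM$. We also decompose all the Hecke translates of the basic object of the Weil
category, and we obtain an unramified Plancherel formula supported on Arthur parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{$S$-duality}
Let $G$ be a connected complex reductive group with Langlands dual $G^\vee$. Let $\bM$ be a finite
dimensional symplectic representation of $G$. We assume throughout that $\bM$ satisfies the anomaly
cancellation condition, see~\S\ref{gen}. In~\cite{BDFRT} a ring object $\CA$ of the derived Satake
category of $G$ is attached to $\bM$. For $\bM=\bN\oplus\bN^*$ it goes back to~\cite{BFN2}. The
equivariant cohomology of $\CA$ is the ring of functions on the Coulomb branch $\CM_C(G,\bM)$.
If we apply the derived Satake equivalence to $\CA$ and then take cohomology, we get a graded
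$G^\vee$-equivariant algebra $R$ over $\Sym(\gv)$. The scheme $\bM^\vee=\Spec R$ is called the
{\em $S$-dual} of $\bM$~\cite[\S1.7]{BDFRT}.

There are two predictions about its shape. Gaiotto and Witten~\cite{GW1,GW2} label supersymmetric
boundary conditions by triples: a homomorphism from $\SL(2)$ to the gauge group, a subgroup
commuting with it, and a superconformal theory acted on by this subgroup. So $\bM^\vee$ should be
assembled from an $\SL(2)$, a subgroup of $G^\vee$, and a cone. Ben-Zvi, Sakellaridis and
Venkatesh~\cite{BZSV} make a precise conjecture of this kind when $\bM$ is hyperspherical. In that
case the cone should be a vector space.

None of the three ingredients is visible in the definition of $R$. In general $\bM^\vee$ is
singular, and the grading of $R$ may be unbounded in both directions. The goal of this paper is to
construct the triple for every $\bM$.

\subsection{Whittaker induction}
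\label{wind}
Let $H$ be a reductive group. By a {\em Hamiltonian $H$-cone} we mean a reduced affine Poisson
scheme $S$ of finite type with a Hamiltonian action of $H$ and an invariant grading
$\BC[S]=\BC\oplus\BC[S]_1\oplus\BC[S]_2\oplus\cdots$, such that the bracket has degree $-2$ and the
moment map has degree $2$.

Assume that $H\subset G^\vee$ commutes with $\iota\colon\SL(2)\to G^\vee$, and let $(e,h,f)$ be the
corresponding triple. For a representation $V$ of $G^\vee$ we denote by $V_n$ the $n$-eigenspace of
$h$. Let $U$ be the unipotent group with Lie algebra $\gv_{<0}$, and let $\psi\in(\gv)^*$ be the
pairing with $e$ under a nondegenerate invariant form. Then $\psi([x,x'])$ is a symplectic form on
$\gv_{-1}$, and $\bW=\Spec\Sym(\gv_{-1})$ is a Hamiltonian $HU$-variety. The Hamiltonian of
$x\in\gv_{-1}$ is $x$ itself, that of $x\in\gv_{\leq-2}$ is the constant $\psi(x)$, and those of
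$\fh$ are quadratic. Following~\cite{BZSV} we set
\[\WInd_{H,\iota}(S)=(T^*G^\vee\times S\times\bW)\tslash HU.\]
This variety is fibered over $G^\vee/HU$. It is graded in such a way that
$(z^h,z)\in G^\vee\times\Gm$ preserves the fiber over the base point and acts on $\BC[S\times\bW]$
through its grading.

\subsection{The structure theorem}
\begin{thm}
\label{main}
The algebra $R$ is a finitely generated commutative Poisson domain. There exist a reductive subgroup
$G^\vee_\bM\subset G^\vee$, a homomorphism $\iota\colon\SL(2)\to G^\vee$ commuting with it, a
Hamiltonian $G^\vee_\bM$-cone $S$, and an isomorphism of graded Hamiltonian $G^\vee$-varieties
\[\bM^\vee\simeq\WInd_{G^\vee_\bM,\iota}(S).\]
\end{thm}

The same data control the Hecke action on the Weil category. Let $\CK=\BC(\!(t)\!)$ and
$\CO=\BC[\![t]\!]$. Let $\CW$ be the Weyl algebra of $\bM_\CK$, and let $\CF=\BC[\bM_\CO]$ be its
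basic module. We write $\CS_V$ for the perverse sheaf on the affine Grassmannian of $G$
corresponding to a representation $V$ of $G^\vee$.

\begin{thm}
\label{hecke}
There are pairwise nonisomorphic simple $G_\CO$-equivariant $\CW$-modules $\CF_E$, numbered by the
irreducible representations $E$ of $G^\vee_\bM$, such that for every $V$
\[\CS_V\star\CF\simeq\bigoplus_{n\in\BZ}\bigoplus_E\Hom_{G^\vee_\bM}(E,V_n)\otimes\CF_E[-n].\]
\end{thm}

\subsection{The dual group and the Arthur $\SL(2)$}
For a coweight $\lambda$ of $G$ we set
\[k(\lambda)=\frac12\sum_\xi|\langle\xi,\lambda\rangle|,\qquad
d(\lambda)=k(\lambda)-\frac12\sum_\alpha|\langle\alpha,\lambda\rangle|.\]
Here $\xi$ runs through the weights of $\bM$ with multiplicities, and $\alpha$ through all the roots
of $G$. After a conjugation we may assume that $h$ is a dominant weight of $G$. Its centralizer
$G^\vee_h$ is a Levi subgroup of $G^\vee$ containing $G^\vee_\bM$.

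\begin{thm}
\label{explicit}
\textup{(a)} The identity component $L_0$ of the generic stabilizer of $\bM$ satisfies
$[L,L]\subset L_0\subset L$ for a Levi subgroup $L\subset G$. The homomorphism $\iota$ is conjugate
to the principal $\SL(2)$ of $L^\vee$.

\textup{(b)} We have $d(\lambda)\geq-\langle h,\lambda\rangle$ for every dominant $\lambda$. The
equality holds if and only if the irreducible $G^\vee_h$-module of highest weight $\lambda$ has a
nonzero $G^\vee_\bM$-invariant vector.

\textup{(c)} The subgroup $G^\vee_\bM$ is spherical in $G^\vee_h$. It is determined by~\textup{(b)}
up to conjugation in $G^\vee_h$.

\textup{(d)} We have $\dim S=\rk G+2\dim G^\vee_\bM-\dim(\gv)^e$.
\end{thm}

If $d(\lambda)>0$ for all $\lambda\neq0$, this just says that $\bM^\vee$ is a cone. Otherwise it
imposes strong restrictions on the weights of $\bM$. For instance, if the generic stabilizer is
finite, then $d\geq0$, and the dominant zeros of $d$ form the weight monoid of an affine spherical
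homogeneous space of $G^\vee$. Whenever~(d) gives $\dim S=0$, the theorem computes $\bM^\vee$
completely, see~\S\ref{examples}.

\subsection{The Weil representation}
Let $\mathsf k$ be a nonarchimedean local field with a uniformizer $\varpi$ and with $q$ elements in
the residue field. We consider the split group $G(\mathsf k)$ and its standard hyperspecial subgroup
$K$. Let $\varphi_\bM$ be the bi-$K$-invariant function with
$\varphi_\bM(\varpi^\lambda)=q^{-k(\lambda)/2}$. It is the absolute value of the spherical matrix
coefficient of the Weil representation, see~\S\ref{planch}. Let $\varphi_s$ be the zonal spherical
function with Satake parameter $s$, and let $d_i$ be the degrees of the basic invariants of the
Weyl group.

\begin{thm}
\label{plancherel}
Let $H_c$ be a maximal compact subgroup of $H=G^\vee_\bM$ with the Haar measure of volume one. Then
$\varphi_\bM=\prod_i(1-q^{-d_i})\int_{H_c}\varphi_{sq^{h/2}}\,\Lambda(s)\,ds$, where
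\[\Lambda(s)=\frac{\det(1-q^{-1}s\mid\fh)}{\prod_{n\geq0}\det(1-q^{-1-n/2}s\mid(\gv)^e_n)}
\sum_{m\geq0}\tr(s^{-1},\BC[S]_m)\,q^{-m/2}.\]
\end{thm}

Thus only Arthur parameters with one and the same $\SL(2)$ occur. The Hilbert series of $S$ takes
the place of the $L$-function of the hyperspherical theory.

\subsection{Idea of the proof}
The variety $\bM^\vee$ has a unique closed $G^\vee\times\Gm$-orbit. The stabilizer of its point $y$
gives the group $G^\vee_\bM$, and the moment map at $y$ gives a nilpotent element $e$. The
difficulty is to show that the grading at $y$ comes from an $\SL(2)$ through $e$, and that it is
positive in the normal directions.

Both statements follow from the decomposition theorem. Locally on the affine Grassmannian, the
translates of $\CF$ are Fourier transforms of exponents of quadratic forms. Hence $\CS_V\star\CF$ is
a projective direct image of a semisimple holonomic $D$-module, and Mochizuki's theorem applies to
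it. On the dual side $\CS_V\star\CF$ becomes the free module $V\otimes R$, and the Lefschetz
operator acts on its fiber at $y$ as $e$. So the hard Lefschetz theorem produces $\iota$. The
positivity is the absence of negative Ext groups between simple modules. Finally, to identify
$\iota$ we estimate the stalk of $\CS_V\star\CF$ at a generic constant loop.

\subsection{Earlier work}
For smooth affine spherical varieties, dual groups were constructed from Hecke actions by Gaitsgory
and Nadler~\cite{GN}. The structure theorem of~\cite{BZSV} presents a hyperspherical variety as a
Whittaker induction. There, smoothness and the compatibility of the grading with an $\SL(2)$
(``neutrality'') are part of the definition. Here neutrality is proved, and smoothness fails.
The Hecke action on $\CF$ and the $S$-dual have been studied for dual pairs, see~\cite{Ly,Fu,Me};
the duality in the opposite direction is treated in~\cite{BFT}.

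The passage from $R$ to a Plancherel formula follows~\cite{BZSV}. For spherical varieties such
formulas are due to Sakellaridis~\cite{Sa}. The relation between the Lefschetz $\SL(2)$ and the
$\SL(2)$ of a nontempered parameter goes back to Arthur~\cite{Ar}. Inequalities between weights and
roots were related to generic stabilizers of homogeneous spaces by Benoist and
Kobayashi~\cite{BK}. The induction in~\S\ref{generic} is borrowed from Knop~\cite{Kn}, and
\S\ref{imprim} is an algebraic version of the symplectic imprimitivity theorem~\cite{Zi}.

Several questions are not settled here. We do not prove the involutivity $(\bM^\vee)^\vee=\bM$
expected in~\cite{BDFRT}. We do not study the singularities of $S$, and we do not compare the Weyl
group of $G^\vee_\bM$ with the little Weyl group of~\cite{Kn}.

\section{Setup and notation}

\subsection{Generalities}
\label{gen}
We fix a Cartan torus $T\subset G$ with Weyl group $W$. The $G_\CO$-orbits
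$j_\lambda\colon\Gr^\lambda\hookrightarrow\Gr=G_\CK/G_\CO$ are numbered by the dominant coweights,
and $d(\lambda)=k(\lambda)-\dim\Gr^\lambda$. We write $V_\lambda$ for the irreducible
$G^\vee$-module with highest weight $\lambda$, and $\CS_\lambda$ for $\CS_{V_\lambda}$.

The anomaly cancellation condition says that $\sum_\xi\langle\xi,\alpha^\vee\rangle^2$ is divisible
by $4$ for every coroot $\alpha^\vee$~\cite[\S4.1]{BDFRT}. It is not affected by adding or removing
a summand $\bN\oplus\bN^*$. The function $k(\lambda)$ is additive modulo $2$, and it is congruent to
$\frac12\sum_\xi\langle\xi,\lambda\rangle^2$. Hence its parity is constant on each connected
component of $\Gr$.

We use the derived Satake equivalence of~\cite{BF}. It is monoidal, and it takes $\CS_V$ to the free
module $V\otimes\Sym(\gv)$, where $\gv$ has degree $2$. It takes the equivariant cohomology to the
restriction to the Kostant slice $\Sigma\subset(\gv)^*$. Adding the loop rotation equivariance
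replaces $\Sym(\gv)$ by the asymptotic enveloping algebra $U_\hbar(\gv)$, and equivariant modules by
Harish-Chandra bimodules.

\subsection{The ring object}
\label{ring}
We fix a square root of the determinant line bundle of $\bM$ as in~\cite[\S4.1]{BDFRT}. Then the
untwisted Satake category acts on $(\CW\modu)^{G_\CO}$. We need the following properties of $\CA$,
see~\cite[\S\S3.1, 3.3, 4.1, 4.2, 4.4]{BDFRT}.

(A1) The ring object $\CA$ is the internal endomorphism algebra of $\CF$. Thus
$\Hom^\bullet(\CS,\CA)=\Hom^\bullet(\CS\star\CF,\CF)$.

(A2) We have $j_\lambda^!\CA\simeq\BC[2\dim\Gr^\lambda-k(\lambda)]$.

(A3) If no weight of $\bM$ takes values of opposite signs on $\lambda$ and $\nu$, the product of the
costalks of $\CA$ at $t^\lambda$ and $t^\nu$ maps isomorphically onto the costalk at
$t^{\lambda+\nu}$. This concerns only the torus $T$, where it is the multiplication formula
of~\cite[Theorem 4.1]{BFN1}.

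(A4) The algebra $H^\bullet_{G_\CO}(\Gr,\CA)=\BC[\CM_C(G,\bM)]$ is a finitely generated commutative
domain of dimension $2\rk G$.

\subsection{A finite dimensional model}
\label{model}
For algebraic holonomic $D$-modules we use the notation and the shifts of constructible sheaves. In
particular, ``stalk'' means $*$-stalk, and $\otimes$ is the $*$-tensor product.

We set $\bM_-=t^{-1}\bM[t^{-1}]$. Let $X=\overline{\Gr}{}^\lambda$, and choose $N$ such that
$t^N\bM_\CO\subset g\bM_\CO$ for all $g\in X$. The Weyl algebra $\CW_N$ of
$t^{-N}\bM_\CO/t^N\bM_\CO$ is the algebra of differential operators on $\bV=\bM_\CO/t^N\bM_\CO$,
where the elements of $\bM_-$ act by multiplication. By Kashiwara's lemma, $\CW_N\modu$ is a full
subcategory of $\CW\modu$, and the embedding is $t$-exact, see~\cite[\S2.4]{BDFRT}. The module $\CF$
is the structure sheaf of $\bV$. We normalize the shifts so that its stalks live in degree zero.

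The following description of the translates of $\CF$ is the de Rham form of the geometric Weil
representation, cf.~\cite{LL}.

\begin{lem}
\label{theta}
There is a holonomic complex $\Theta$ on $X\times\bV$ with the following properties.

\textup{(a)} We have $\CS_\lambda\star\CF=\on{pr}_{\bV*}(\CS_\lambda\otimes\Theta)$.

\textup{(b)} The complex $\CS_\lambda\otimes\Theta[\dim\bV]$ is a simple holonomic $D$-module.

\textup{(c)} Over a locally closed subvariety of $X$ where $\dim(g\bM_\CO\cap\bM_-)$ takes a
constant value $k$, the complex $\Theta$ is a rank one connection on the subbundle
$\{(g,v):v\in g\bM_\CO+\bM_-\}$, extended by zero and placed in degree $k$.
\end{lem}

\begin{proof}
The modules $\CW_N/\CW_N\ell$ form a family over the Grassmannian of Lagrangian subspaces $\ell$.
This family has a flat connection twisted by a square root of the determinant line bundle. We pull it
back along $g\mapsto g\bM_\CO/t^N\bM_\CO$ and untwist it by the square root fixed in~\S\ref{ring}.
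The result $\Theta$ is the family of translates $g\CF$. The convolution is by definition the direct
image of the tensor product with this family.

On the open set of Lagrangians transversal to a given one, a constant symplectic change of
generators of $\CW_N$ turns the family into the rank one connection $\exp(Q_\ell)$, where $Q_\ell$
is a quadratic form. Such a change is a composition of linear substitutions, multiplications by
exponents of quadratic forms, and partial Fourier transforms. So it preserves holonomicity and
simplicity, and it commutes with the $*$- and $!$-operations along the base. It follows that the two
kinds of tensor product with $\Theta$ agree up to the normalizing shift, which gives~(a). It also
follows that the module in~(b) is simple over each chart meeting $X$. Since $X$ is irreducible, it
is simple.

Finally, $\CW_N/\CW_N\ell$ is the direct image of a rank one connection on the zero locus of the
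linear functions from $\ell\cap\bM_-$. This locus is the image of $\ell$ in $\bV$. The description
holds in any family where its codimension $k$ is constant, which gives~(c).
\end{proof}

\subsection{The decomposition theorem}
Let $\CL$ be the determinant line bundle on $\Gr$ attached to a faithful representation of $G$. It
is ample, $G_\CO$-equivariant and multiplicative. Its first Chern class defines morphisms
$\eta\colon\CS_V\to\CS_V[2]$.

\begin{prop}
\label{decomp}
The object $\CS_V\star\CF$ of $(\CW\modu)^{G_\CO}$ is a finite direct sum of shifts of simple
modules. For $n\geq0$ the map $\eta^n\colon H^{-n}(\CS_V\star\CF)\to H^n(\CS_V\star\CF)$ is an
isomorphism.
\end{prop}

\begin{proof}
By Mochizuki's theorem~\cite{Mo}, the direct image of a semisimple algebraic holonomic $D$-module
under a projective morphism has semisimple cohomology modules and satisfies the relative hard
Lefschetz theorem. We apply it to Lemma~\ref{theta}(a,b). The functor forgetting the equivariance is
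$t$-exact. Since $G_\CO$ is connected, this functor is fully faithful on the heart, and its image is
closed under subquotients. So both conclusions hold in the equivariant category. By Deligne's
criterion~\cite{De}, a bounded complex satisfying the hard Lefschetz theorem is the direct sum of its
shifted cohomology objects.
\end{proof}

\section{The $S$-dual variety}

\subsection{Generators}
By definition, $\Hom_{G^\vee}(V,R)=\Hom^\bullet(\CS_V,\CA)$. In particular, (A2) gives
\begin{equation}
\label{invariants}
R^{G^\vee}=H^\bullet_G(\mathrm{pt})=\Sym(\gv)^{G^\vee}.
\end{equation}

\begin{lem}
\label{filtration}
\textup{(a)} The space $\Hom^\bullet(\CS_V,\CA)$ has a finite filtration with subquotients
$\Hom^\bullet(j_\nu^*\CS_V,j_\nu^!\CA)$. It is free over $H^\bullet_G(\mathrm{pt})$.

\textup{(b)} For every dominant $\lambda$ there is a morphism
$r_\lambda\colon\CS_\lambda\to\CA[d(\lambda)]$ such that $j_\lambda^!r_\lambda$ is an isomorphism.
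For any choice of these morphisms, the corresponding copies of $V_\lambda$ generate $R$ as a
$\Sym(\gv)$-module.
\end{lem}

\begin{proof}
We may assume that $V$ is irreducible, so that $\CS_V$ lives on one component of $\Gr$. The
complexes $j_\nu^*\CS_V$ are sums of constant sheaves in degrees of one parity. The same is true of
$j_\nu^!\CA$, by (A2) and~\S\ref{gen}. The ring $H^\bullet_{G_\CO}(\Gr^\nu)=\BC[\ft]^{W_\nu}$ is even
and free over $\BC[\ft]^W$. So the long exact sequences of the filtration of $\CA$ by support break
into short ones. This proves~(a) and the existence of $r_\lambda$.

Assume that $u\in\Hom^\bullet(\CS_V,\CA)$ factors through $i_*i^!\CA$, where $i$ is the embedding of
a closed finite union of orbits. Let $\Gr^\nu$ be open in this union. By the same parity argument,
the map
\[\Hom^\bullet(\CS_V,\CS_\nu)\to\Hom^\bullet(j_\nu^*\CS_V,j_\nu^!\CS_\nu)\]
is onto. Hence for some $v\in\Hom^\bullet(\CS_V,\CS_\nu)=\Hom_{G^\vee}(V,V_\nu\otimes\Sym(\gv))$ the
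difference $u-r_\nu v$ is supported on a smaller union. The claim follows by induction.
\end{proof}

\begin{lem}
The algebra $R$ is finitely generated.
\end{lem}

\begin{proof}
The weight hyperplanes of $\bM$ cut the dominant cone into finitely many rational polyhedral cones.
Let $\lambda,\nu$ lie in one of them. The fiber of the convolution morphism
$\overline{\Gr}{}^\lambda\widetilde\times\overline{\Gr}{}^\nu\to\Gr$ over $t^{\lambda+\nu}$ is a
single point. So by (A3) the restriction of the product $r_\lambda r_\nu$ to the summand
$\CS_{\lambda+\nu}\subset\CS_\lambda\star\CS_\nu$ can serve as $r_{\lambda+\nu}$. The monoid of
coweights in each cone is finitely generated. It remains to apply Lemma~\ref{filtration}(b).
\end{proof}

\subsection{The Poisson structure}
\begin{lem}
\label{domain}
The algebra $R$ is a commutative domain of dimension $\dim G+\rk G$. It has a $G^\vee$-invariant
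Poisson bracket of degree $-2$, and the structure morphism $\mu\colon\bM^\vee\to(\gv)^*$ is a moment
map.
\end{lem}

\begin{proof}
The action map $G^\vee\times\Sigma\to(\gv)^*$ is smooth of relative dimension $\rk G$, and its image
is the regular locus. The pullback along this map is a homomorphism of algebras
$R\to\BC[G^\vee]\otimes\BC[\CM_C(G,\bM)]$. An element of its kernel is supported off the regular
locus, so it is killed by a power of the discriminant. By Lemma~\ref{filtration}(a) it is zero. Now
the first statement follows from (A4).

A double cover of the group of loop rotations acts on $\bM_\CK(dt)^{1/2}$. It preserves the
symplectic form and the lattice $\bM_\CO$, so $\CA$ is equivariant for it as a ring object. Using the
Hom spaces equivariant for this group as well, we obtain an algebra $R_\hbar$ in Harish-Chandra
bimodules over $U_\hbar(\gv)$. The proof of Lemma~\ref{filtration}(a) shows that $R_\hbar$ is free
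over $\BC[\hbar]$ and that $R_\hbar/\hbar R_\hbar=R$. Since $\deg\hbar=2$, the commutator gives a
Poisson bracket of degree $-2$. For $x\in\gv$, the commutator with $x$ in a Harish-Chandra bimodule
is $\hbar$ times the action of $x$. So $\mu$ is a moment map.
\end{proof}

\section{The structure theorem}

\subsection{The closed orbit}
\label{closed}
Let $\hG=G^\vee\times\Gm$, where $z\in\Gm$ acts on the degree $n$ part of $R$ by $z^n$. Let
$\chi\colon\hG\to\Gm$ be the projection. The zero fiber of $\bM^\vee\to\Spec R^{G^\vee}$ contains a
unique closed $G^\vee$-orbit, which is therefore $\Gm$-stable. By~\eqref{invariants} we have
$R^{\hG}=\BC$, so this is the only closed $\hG$-orbit in $\bM^\vee$.

We choose a point $y$ of this orbit, and we denote its stabilizers by $H\subset G^\vee$ and
$\hH\subset\hG$. They are reductive by Matsushima's theorem, and $\chi(\hH)=\Gm$. The element
$\mu(y)$ is nilpotent. We set $G^\vee_\bM=H$. By Luna's slice theorem~\cite{Lu},
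\[\bM^\vee=\hG\times^{\hH}Y=G^\vee\times^HY\]
for a closed $\hH$-stable subvariety $Y\ni y$.

For a representation $E$ of $\hH$, let $P_E$ be the module of sections of the vector bundle
$\hG\times^{\hH}(Y\times E)$ on $\bM^\vee$. Its fiber at $y$ is $E$. Every nonzero direct summand of
$P_E$ has a nonzero fiber at $y$, since its support is closed and invariant. So $P_E$ is
indecomposable if $E$ is irreducible. If $V$ is a representation of $G^\vee$, then
$P_{V\otimes\chi^n}$ is the free module $V\otimes R$ with generators in degree $n$.

By (A1) and the rigidity of the Satake category,
\[\Hom^\bullet(\CS_V\star\CF,\CS_{V'}\star\CF)=\Hom_{G^\vee,R}(V\otimes R,V'\otimes R),\]
compatibly with compositions. Every representation of $\hH$ is a direct summand of a representation
of $\hG$. Passing to direct summands, we obtain objects $\CP(E)$ of $(\CW\modu)^{G_\CO}$, additive
in $E$, such that $\CP(V)=\CS_V\star\CF$, $\CP(E\otimes\chi)=\CP(E)[-1]$, and
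\begin{equation}
\label{homs}
\Hom(\CP(E),\CP(E'))=\Hom_{\hG,R}(P_E,P_{E'})=\Hom_{\hH}(E,E'\otimes\BC[Y]).
\end{equation}

Let $E$ be irreducible. Then $\CP(E)$ is indecomposable. By Proposition~\ref{decomp} it is a simple
module placed in some cohomological degree $n(E)$. We have $n(\BC)=0$ and
$n(E\otimes\chi)=n(E)+1$. For an arbitrary representation $E$ of $\hH$, let $E_{(n)}$ be the sum of
its irreducible subrepresentations $E'$ with $n(E')=n$. Then $E=\bigoplus_nE_{(n)}$, and different
summands have no irreducible constituents in common.

\subsection{The Lefschetz $\SL(2)$}
\begin{prop}
\label{neutral}
There is a homomorphism $\iota\colon\SL(2)\to G^\vee$ commuting with $H$, whose triple $(e,h,f)$ has
the following properties.

\textup{(a)} The functional $\psi=\mu(y)$ is the pairing with $e$ under a nondegenerate invariant
form on $\gv$.

\textup{(b)} We have $V_{(n)}=V_n$ for every representation $V$ of $G^\vee$.

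\textup{(c)} The cocharacter $\hat h(z)=(z^h,z)$ lies in $\hH$, and $\hH=H\times\hat h(\Gm)$.

\textup{(d)} The weights of $\hat h$ in $\BC[Y]/\BC$ are positive.
\end{prop}

\begin{proof}
Under the derived Satake equivalence, $\eta\colon\CS_V\to\CS_V[2]$ becomes an equivariant linear map
$(\gv)^*\to\on{End}V$. These maps are functorial in $V$. They satisfy the Leibniz rule for tensor
products because $\CL$ is multiplicative. By the Tannakian formalism, they come from an equivariant
linear map $\kappa\colon(\gv)^*\to\gv$. This map does not vanish on any simple factor of $\gv$.
Indeed, if $V$ is the adjoint representation of such a factor, then $\eta$ acts nontrivially on
$H^\bullet(\Gr,\CS_V)$. We set $e=\kappa(\mu(y))$. Since $\mu(y)$ is nilpotent, (a) holds.

The morphism $\eta\colon\CS_V\star\CF\to\CS_V\star\CF[2]$ corresponds to a map of free $R$-modules.
Its fiber at $y$ is the $\hH$-equivariant map $e\colon V\to V\otimes\chi^{-2}$. Hence
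$eV_{(n)}\subset V_{(n+2)}$. The summand $\CP(V_{(n)})$ of $\CS_V\star\CF$ is concentrated in degree
$n$. So Proposition~\ref{decomp} says that the component
$\CP(V_{(-n)})\to\CP(V_{(n)})[2n]$ of $\eta^n$ is an isomorphism. Passing to the fiber at $y$, we
get isomorphisms
\begin{equation}
\label{lefschetz}
e^n\colon V_{(-n)}\xrightarrow{\ \sim\ }V_{(n)},\qquad n\geq0.
\end{equation}

Thus $V=\bigoplus V_{(n)}$ splits the Jacobson--Morozov filtration of $e$. It is the only
$\hH$-stable splitting, since the summands have no constituents in common. The Jacobson--Morozov
filtration is compatible with tensor products, and by uniqueness so is this splitting. Therefore it
is the eigenspace decomposition of a cocharacter $h$ of $G^\vee$.

By~\eqref{lefschetz}, there is a unique operator $f$ on each $V$ completing $e,h$ to an
$\mathfrak{sl}_2$-triple. By uniqueness again, these operators are functorial and satisfy the Leibniz
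rule. So they come from an element $f\in\gv$. The group $H$ centralizes $e$ and $h$, hence also $f$.
This constructs $\iota$ and proves~(b).

For any representation $E$ of $\hG$, the element $\hat h(z)$ acts on $E_{(n)}$ by $z^n$. In
particular it fixes $\BC[\hG]^{\hH}$ pointwise. Since $\hG/\hH$ is affine, we get $\hat h(z)\in\hH$.
As $\chi(\hat h(z))=z$, this proves~(c).

Finally, let $E$ be irreducible, and write $\CP(E)=\CF'[-n(E)]$ with $\CF'$ simple.
By~\eqref{homs},
\[\Hom_{\hH}(E,\BC[Y])=\on{Ext}^{n(E)}(\CF',\CF).\]
The right hand side vanishes if $n(E)<0$. If $n(E)=0$, it vanishes unless $\CF'\simeq\CF$. In the
latter case $E$ is trivial, and the space is one dimensional. This proves~(d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hecke}]
We extend an irreducible representation $E$ of $H$ to $\hH$ by letting $\hat h$ act trivially, and
we set $\CF_E=\CP(E)$. This is a simple module in degree zero. It determines $P_E$, hence $E$. The
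required formula is obtained by applying $\CP$ to the decomposition of $V$ under $\hH$.
\end{proof}

\subsection{Imprimitivity}
\label{imprim}
We now finish the proof of Theorem~\ref{main}. In this subsection ``degree'' means the weight of
$\hat h$. The Poisson bracket still has degree $-2$. The Hamiltonian $\mu_x$ of $x\in\gv_n$ has
degree $n+2$.

Let $U$ be as in~\S\ref{wind}, and let $Q=HU$. We consider the projection
$\pi\colon\bM^\vee=G^\vee\times^HY\to G^\vee/Q$. Its fiber over the base point $o$ is
$Z\simeq U\times Y$. By Proposition~\ref{neutral}(d), the space $\BC[Z]/\BC$ lives in positive
degrees. On the other hand, the cotangent space $\fq^\perp=(\gv_{\geq0}/\fh)^*$ at $o$ lives in
nonpositive degrees.

Let $a,b$ be functions on $G^\vee/Q$ defined near $o$. The restriction of $\{\pi^*a,\pi^*b\}$ to $Z$
depends only on the differentials of $a,b$ at $o$. The resulting map
$\Lambda^2\fq^\perp\to\BC[Z]$ has degree $-2$, so it vanishes. By equivariance, the functions pulled
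back from $G^\vee/Q$ Poisson commute everywhere.

Hence the derivation $\{\pi^*a,-\}$ preserves the ideal of $Z$. It induces a derivation
$\partial_\zeta$ of $\BC[Z]$ that depends only on $\zeta=d_oa\in\fq^\perp$. These derivations
commute. They lower the degree, so they are locally nilpotent. Let $B\subset\BC[Z]$ be their common
kernel. As in any coisotropic reduction, $B$ is a Poisson algebra: the bracket of two elements is
the restriction to $Z$ of the bracket of their lifts.

By the definition of a moment map, $\partial_\zeta\mu_x=\pm\langle\zeta,x\rangle$ for $x\in\gv$. So
the functions $\mu_x$ with $x\in\fq$ lie in $B$, and they form a moment map for the action of $Q$ on
$B$. The remaining $\mu_x$ provide coordinates dual to the derivations $\partial_\zeta$. By Taylor's
formula,
\begin{equation}
\label{fiber}
\BC[Z]=B\otimes_{\Sym(\fq)}\Sym(\gv).
\end{equation}
Therefore $\bM^\vee=G^\vee\times^QZ=(T^*G^\vee\times\Spec B)\tslash Q$, compatibly with the gradings
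and the moment maps.

This identification respects the Poisson brackets. Indeed, both brackets are $G^\vee$-invariant, so
it suffices to compare their restrictions to $Z$. The module of differentials of $\bM^\vee$
restricted to $Z$ is generated by the differentials of the functions $\mu_x$, the functions
$\pi^*a$, and the lifts of elements of $B$. For both brackets, $\mu_x$ acts as $x$, the function
$\pi^*a$ acts as $\partial_\zeta$, and the bracket of two lifts restricts to the bracket in $B$.

It remains to describe $B$. For $x\in\gv_{\leq-2}$ the element $\mu_x\in B$ has nonpositive degree.
So it is the constant $\mu_x(y)=\psi(x)$. For $x,x'\in\gv_{-1}$ we get
$\{\mu_x,\mu_{x'}\}=\psi([x,x'])$, and this form is nondegenerate. The derivations $\{\mu_x,-\}$ with
$x\in\gv_{-1}$ commute and have degree $-1$. We define $\BC[S]$ as their common kernel. Applying
Taylor's formula once more, we obtain an isomorphism of Poisson algebras
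\begin{equation}
\label{splitting}
B=\BC[S]\otimes\Sym(\gv_{-1}).
\end{equation}
The group $U$ acts trivially on $\BC[S]$. For $x\in\fh$, the difference between $\mu_x$ and the
quadratic Hamiltonian of $x$ on $\bW$ commutes with $\gv_{-1}$. So it lies in $\BC[S]$, and these
differences form a moment map for $H$.

By~\eqref{fiber} and~\eqref{splitting}, $\BC[Z]$ is a polynomial algebra over $\BC[S]$. Hence
$\BC[S]$ is reduced, finitely generated and positively graded. Thus $S$ is a Hamiltonian $H$-cone,
and $\bM^\vee\simeq\WInd_{H,\iota}(S)$. Theorem~\ref{main} is proved.\qed

\section{The dual group and the Arthur $\SL(2)$}

In this section we prove Theorem~\ref{explicit}. We fix a rational $W$-invariant Euclidean structure
on the space of real coweights. The dual form on the weights extends to an invariant form
$(\,,)$ on $\gv$.

\subsection{The dual group}
\label{dualgroup}
Let $\BC[Y]_m$ denote the weight spaces of $\hat h$, and let $R_m$ denote the graded components of
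$R$. By~\eqref{homs},
\begin{equation}
\label{multiplicity}
\Hom_{G^\vee}(V,R_m)=\bigoplus_n\Hom_H(V_n,\BC[Y]_{n+m}).
\end{equation}
The largest eigenvalue of $h$ on $V_\lambda$ is $\langle h,\lambda\rangle$. Its eigenspace
$V_\lambda^{\mathrm{top}}$ is the irreducible $G^\vee_h$-module of highest weight $\lambda$. So
$V_\lambda$ occurs in $R$ only in degrees $\geq-\langle h,\lambda\rangle$, and its multiplicity in
degree $-\langle h,\lambda\rangle$ is $\dim(V_\lambda^{\mathrm{top}})^H$. The existence of
$r_\lambda$ now gives $d(\lambda)\geq-\langle h,\lambda\rangle$.

We compute the same multiplicity by Lemma~\ref{filtration}(a). The subquotient with $\nu=\lambda$
starts with a one dimensional space in degree $d(\lambda)$. For $\nu<\lambda$, the complex
$j_\nu^*\CS_\lambda$ lives in degrees $<-\dim\Gr^\nu$. So the corresponding subquotient lives in
degrees
\[>d(\nu)\geq-\langle h,\nu\rangle\geq-\langle h,\lambda\rangle.\]
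Hence $\dim(V_\lambda^{\mathrm{top}})^H$ equals $1$ if $d(\lambda)=-\langle h,\lambda\rangle$, and
it equals $0$ otherwise. This proves~(b).

Let $\lambda_0$ be a coweight which is a positive multiple of the vector dual to $h$. It is a
character of $G^\vee_h$, and its differential is proportional to $(h,-)$. For $x\in\fh$ we have
$(h,x)=(e,[f,x])=0$. So after passing to a multiple we may assume that $\lambda_0$ is trivial on
$H$.

Every irreducible $G^\vee_h$-module becomes isomorphic to some $V_\lambda^{\mathrm{top}}$ after a
twist by a large multiple of $\lambda_0$. Thus $\BC[G^\vee_h/H]$ is multiplicity free, and its
highest weights are determined by~(b). By Losev's theorem~\cite{Lo}, a smooth affine spherical
variety is determined up to equivariant isomorphism by its monoid of highest weights. This
proves~(c).

Finally, $\dim(\gv)^e=\dim\gv_0+\dim\gv_{-1}$. Therefore
\[\dim\WInd_{H,\iota}(S)=\dim G+\dim(\gv)^e-2\dim H+\dim S.\]
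Comparing this with Lemma~\ref{domain}, we get~(d).

\subsection{Generic stabilizers}
\label{generic}
The next lemma is a consequence of the methods of~\cite{Kn}. We give the proof in order to show
where the anomaly enters.

\begin{lem}
\label{stabilizer}
There are a point $x\in\bM$ with closed orbit and a Levi subgroup $L\subset G$ such that
$L_0=G_x^\circ$ satisfies $[L,L]\subset L_0\subset L$ and acts trivially on $\bM/\fg x$.
\end{lem}

\begin{proof}
We argue by induction on $\dim G$. If $G$ acts trivially, we take $x=0$.

Otherwise, consider the nonzero highest weights $\xi$ of $\bM$. If $2\xi$ is a root, then $\xi$ is
the highest weight of the defining representation of a direct factor $\Sp(2n)$ of $G$. Suppose that
all the nontrivial summands of $\bM$ are of this kind and occur with multiplicity one. Then the
anomaly cancellation condition fails for the coroot of $2\xi$. So we can choose $\xi$ such that
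either $2\xi$ is not a root, or the corresponding isotypic component is $\BC^{2n}\otimes E$ for a
quadratic space $E$ of dimension at least two.

In both cases there are a highest vector $v$ of weight $\xi$ and a lowest vector $v'$ of weight
$-\xi$ such that $\langle v,v'\rangle\neq0$, and the moment map $\mu_\bM$ of $\bM$ vanishes at $v$
and $v'$. In the first case the vanishing is forced by the weights. In the second case we use
isotropic vectors of $E$.

We set $x_1=v+v'$. Then $\zeta=\mu_\bM(x_1)$ is a nonzero multiple of $\xi\in\ft^*$. Its stabilizer
is a Levi subgroup $L_1$, which acts on $v$ and $v'$ by the characters $\xi$ and $-\xi$. So
$G_1=G_{x_1}$ is the kernel of $\xi$ in $L_1$. The orbit $L_1x_1$ is a closed hyperbola, and
$\mu_\bM^{-1}(G\zeta)=G\times^{L_1}\mu_\bM^{-1}(\zeta)$ is closed in $\bM$. Hence $Gx_1$ is closed.

As a $G_1$-module, $\fg x_1$ is isomorphic to $\fu_1\oplus\fu_1^*\oplus\BC$, where $\fu_1$ is the
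nilpotent radical of a parabolic subalgebra with Levi factor $\fl_1$. Therefore
$(\bM/\fg x_1)\oplus\BC$ is an anomaly free symplectic representation of $G_1^\circ$. The induction
hypothesis gives a point $x'\in\bM/\fg x_1$ and a Levi subgroup $L'\subset G_1^\circ$. By Luna's
slice theorem, a small nonzero multiple of $x'$ corresponds to a point $x\in\bM$ with closed orbit,
with the same stabilizer and the same normal space. It remains to take $L=L'\cdot Z(L_1)^\circ$.
\end{proof}

By the slice theorem at $x$, the group $L_0$ is the identity component of the generic stabilizer of
$\bM$. We may assume that $T\subset L$. Then $T_0=(T\cap L_0)^\circ$ is a Cartan torus of $L_0$. Up
to trivial summands, the $L_0$-modules $\bM$ and $\fg/\fl_0$ are isomorphic. So for every coweight
$\nu$ of $T_0$ which is dominant for $L$ we have
\begin{equation}
\label{restriction}
d(\nu)=-\langle2\rho_L,\nu\rangle,
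\end{equation}
where $2\rho_L$ is the sum of the positive roots of $L$.

\subsection{Stalks at constant loops}
\begin{lem}
\label{stalk}
Let $x$ be as in Lemma~\ref{stabilizer}, viewed as a point of $\bM_\CO$. Assume that the stalk of
$\CS_\lambda\star\CF$ at $x$ is nonzero in degree $m$. Then $m\geq d(\nu)$ for some coweight $\nu$
of $T_0$ with $t^\nu\in\overline{\Gr}{}^\lambda$.
\end{lem}

\begin{proof}
By Lemma~\ref{theta}(a) and the proper base change, the stalk is
$H^\bullet_c(X,\CS_\lambda\otimes\Theta_x)$. Here $X=\overline{\Gr}{}^\lambda$, and $\Theta_x$ is the
restriction of $\Theta$ to $X\times\{x\}$. We stratify $X$ by its intersections $X_\nu$ with the
$G[t^{-1}]$-orbits of the points $t^\nu\in X$.

Let $G_-$ be the kernel of the evaluation $G[t^{-1}]\to G$ at infinity. There is a projection
$X_\nu\to Gt^\nu$, whose fiber over a point $g$ is the transversal slice $X_g=X\cap G_-g$. It is
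well known that $X_g$ is affine, and that $\CS_\lambda|_{X_g}[-\dim\Gr^\nu]$ is perverse.

The group $G[t^{-1}]$ preserves $\bM_-$. So the number $k$ of Lemma~\ref{theta}(c) equals $k(\nu)$
everywhere on $X_\nu$. For $u\in G_-$ we have $ux-x\in\bM_-$. For $g\in Gt^\nu$ the lattice
$g\bM_\CO$ is stable under the loop rotations. Therefore
\[x\in ug\bM_\CO+\bM_-\iff x\in g\bM_\CO+\bM_-\iff x\in g\bM_\CO.\]
If $x\notin g\bM_\CO$, then $\Theta_x$ vanishes on $X_g$. Otherwise it is a rank one connection on
the whole of $X_g$, placed in degree $k(\nu)$. By the Artin vanishing theorem,
$H^\bullet_c(X_g,\CS_\lambda\otimes\Theta_x)$ then lives in degrees
$\geq k(\nu)-\dim\Gr^\nu=d(\nu)$. Taking the cohomology with compact supports along $Gt^\nu$ does
not lower this bound.

It remains to check that $\nu$ is conjugate to a coweight of $T_0$ whenever $x\in g\bM_\CO$ for some
$g\in Gt^\nu$. The loop $g^{-1}x$ lies in $\bM_\CO$. Since $Gx$ is closed, it is an $\CO$-point of
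$Gx\simeq G/G_x$. So it lies in $G_\CO x$. Hence $g$ belongs to the affine Grassmannian of $L_0$,
and the claim follows from the Cartan decomposition for $L_0$.
\end{proof}

\subsection{The Arthur $\SL(2)$}
Take $\lambda_0$ as in~\S\ref{dualgroup}, and set $m=\langle h,\lambda_0\rangle=|h||\lambda_0|$. The
$m$-eigenspace of $h$ in $V_{\lambda_0}$ is the trivial representation of $H$.
By~\eqref{lefschetz}, so is the $(-m)$-eigenspace. Therefore $\CF[m]$ is a direct summand of
$\CS_{\lambda_0}\star\CF$, and the stalk of this complex at $x$ is nonzero in degree $-m$.

By Lemma~\ref{stalk} and~\eqref{restriction}, there is a coweight $\nu$ with
$|\nu|\leq|\lambda_0|$ such that
\[|h||\lambda_0|\leq\langle2\rho_L,\nu\rangle\leq|2\rho_L||\lambda_0|.\]
Since $\lambda_0=0$ only if $h=0$, we conclude that $|h|\leq|2\rho_L|$.

If $\rho_L=0$, we get $h=0$. Otherwise let $\nu$ be a coweight of $T\cap[L,L]$ which is a positive
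multiple of the vector dual to $\rho_L$. Let $\nu^+$ be its dominant $W$-conjugate.
By~\eqref{restriction} and part~(b),
\[|2\rho_L||\nu|=-d(\nu)\leq\langle h,\nu^+\rangle\leq|h||\nu|\leq|2\rho_L||\nu|.\]
So all these inequalities are equalities, and $h$ is the dominant $W$-conjugate of $2\rho_L$. An
$\mathfrak{sl}_2$-triple is determined up to conjugation by its semisimple element. The semisimple
element of the principal triple of $L^\vee$ is $2\rho_L$. This proves~(a) and completes the proof of
Theorem~\ref{explicit}.\qed

\section{Odds and ends}

\subsection{The Plancherel formula}
\label{planch}
\begin{proof}[Proof of Theorem~\ref{plancherel}]
We normalize the Haar measure so that $K$ has volume one. Let $T_V$ be the element of the spherical
Hecke algebra such that $\int T_V\varphi_s=\tr(s,V)$ for all $s$. The functions $T_V$ span this
algebra. So it suffices to integrate both sides of the desired formula against $T_V$.

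Let $p_\nu$ be the Hilbert series of $\BC[\ft]^{W_\nu}$, graded by the degree of polynomials,
evaluated at $q^{-1}$. In particular $p_0=\prod_i(1-q^{-d_i})^{-1}$. The volume of $K\varpi^\nu K$
is $q^{\dim\Gr^\nu}p_\nu/p_0$. By~\cite{Lus},
\[T_V(\varpi^\nu)=\sum_i\dim H^i(\CS_V)_{t^\nu}\,q^{i/2}.\]
Hence (A2) and Lemma~\ref{filtration}(a) give
\[\sum_m\dim\Hom_{G^\vee}(V,R_m)\,q^{-m/2}
=\sum_\nu T_V(\varpi^\nu)\,q^{\dim\Gr^\nu-k(\nu)/2}\,p_\nu=p_0\int T_V\varphi_\bM.\]
By~\eqref{multiplicity}, the left hand side equals
\[\int_{H_c}\tr(sq^{h/2},V)\sum_{m\geq0}\tr(s^{-1},\BC[Y]_m)\,q^{-m/2}\,ds.\]
The series converges uniformly, since $\dim\BC[Y]_m$ grows at most polynomially.

It remains to show that the sum of this series is $\Lambda(s)$. We compare two descriptions of
$\BC[Z]$. Since $Z\simeq U\times Y$, it is a polynomial algebra over $\BC[Y]$ on the spaces $\gv_n$
with $n\geq1$, placed in degree $n$. By~\eqref{fiber} and~\eqref{splitting}, it is also a polynomial
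algebra over $\BC[S]$. The generators are now $\gv_{-1}$ in degree $1$, the space $\gv_0/\fh$ in
degree $2$, and $\gv_n$ in degree $n+2$ for $n\geq1$. As $H$-modules, $\gv_{-1}\simeq\gv_1$ and
$\gv_n\simeq\gv_{n+2}\oplus(\gv)^e_n$ for $n\geq0$. All these modules are self-dual. The formula for
$\Lambda$ follows.
\end{proof}

Let us spell out the relation to the Weil representation $\omega$. Assume that $q$ is odd, and that
the homomorphism $G\to\Sp(\bM)$ has a model over the integers of $\mathsf k$ for a self-dual lattice.
We use an unramified additive character, and we denote by $\phi_0$ the unit spherical vector of
$\omega$. The Schr\"odinger model for a $T$-stable polarization shows that
$|\langle\omega(g)\phi_0,\phi_0\rangle|=\varphi_\bM(g)$.

\begin{cor}
Assume that the metaplectic extension by the unit circle is split over $G(\mathsf k)$ in such a way
that $\langle\omega(g)\phi_0,\phi_0\rangle>0$ for all $g$. Then the spectral measure of $\phi_0$ is
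the direct image of $p_0^{-1}\Lambda(s)\,ds$ under $s\mapsto sq^{h/2}$.
\end{cor}

\begin{proof}
The parameters $sq^{h/2}$ are Hermitian, since $\iota(\SL(2))$ contains an element conjugating $h$
to $-h$. So both measures are supported on a compact set of Hermitian characters of the Hecke
algebra. By Theorem~\ref{plancherel} they agree on the Hecke algebra. By the Stone--Weierstrass
theorem they are equal.
\end{proof}

The positivity assumption is mild. For any splitting under which $K$ fixes $\phi_0$, the phase of the
coefficient at $\varpi^\lambda$ is a $W$-invariant character of the coweight lattice. If $G$ has no
direct factor $\Sp(2n)$ with $n\geq1$, such a character is trivial on the coroots. It is then removed
by an unramified twist of the splitting. Note that the corollary concerns only the subrepresentation
generated by $\phi_0$.

\subsection{Examples}
\label{examples}
We illustrate how Theorem~\ref{explicit} computes $\bM^\vee$.

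First let $G=\Sp(2r)\times\SO(2N)$ and $\bM=\BC^{2r}\otimes\BC^{2N}$, where $r=N$ or $r=N-1$. The
answers in these two cases were conjectured in~\cite[\S1.7]{BDFRT}; see~\cite{Me} for earlier work
on orthosymplectic pairs. For a dominant coweight $(\lambda,\nu)$ and an integer $j\geq1$ we set
$a_j=\#\{i:\lambda_i<j\}$ and $b_j=\#\{i:|\nu_i|<j\}$. Using the identity
$|u+v|+|u-v|=2\max(|u|,|v|)$, we find
\[d(\lambda,\nu)=\sum_{j\geq1}(b_j-a_j)(b_j-a_j-1).\]
So $d\geq0$. Since $d(\lambda_0)=-|h||\lambda_0|$, we get $h=0$. Moreover, $d$ vanishes exactly when
$b_j-a_j\in\{0,1\}$ for all $j$. This is the interlacing condition in the branching rule from
$\SO(n)$ to $\SO(n-1)$, where $n=N+r+1$. By Theorem~\ref{explicit}(c), the group $G^\vee_\bM$ is the
diagonal $\SO(n-1)$ in $G^\vee=\SO(n)\times\SO(n-1)$. By~(d), the cone $S$ is a point. Hence
$\bM^\vee\simeq T^*\SO(n)$.

Now let $G$ be simply connected of type $E_7$, and let $\bM=\BC^{56}$. The generic stabilizer is of
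type $E_6$. So $e$ is a nilpotent element of type $E_6$. Its centralizer has dimension $13$, and the
centralizer of $\iota$ in $G^\vee$ is connected of type $A_1$. By~(d) we have
$\dim S=2\dim G^\vee_\bM-6$. Therefore $G^\vee_\bM$ is the whole centralizer of $\iota$, and
$\bM^\vee$ is the Whittaker induction of a point.

\subsection{Zero dimensional leaves}
The Coulomb branch is the Whittaker reduction $\mu^{-1}(\Sigma)$ of $\bM^\vee$. In the cotangent
case, Webster~\cite{We} reduces the classification of symplectic leaves of Coulomb branches to that
of the zero dimensional ones. They lie over $0\in\ft/W$, and their existence is a delicate question
for bad theories. The structure theorem gives a necessary condition.

\begin{cor}
Assume that $\CM_C(G,\bM)$ has a zero dimensional symplectic leaf over $0\in\ft/W$. Then
$d(\lambda)>0$ for all $\lambda\neq0$, and $\bM^\vee$ is a cone.
\end{cor}

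\begin{proof}
Let $p\in\mu^{-1}(\Sigma)$ be such a leaf. Then $\mu(p)$ is regular nilpotent. By Kostant's theorem,
its centralizer in $\gv$ is spanned by the differentials of the invariant polynomials. The
Hamiltonian vector fields of these polynomials vanish at $p$. So $G^\vee p$ is a finite cover of the
regular orbit in the nilpotent cone $\CN$.

The complement of this orbit has codimension at least two in the normal variety $\CN$. Hence
$\BC[G^\vee p]$ is finite over $\BC[\CN]$, and $\overline{G^\vee p}\to\CN$ is finite and surjective.
Its fiber over $0$ consists of $G^\vee$-fixed points. So the closed orbit of~\S\ref{closed} is a
point. This means that $G^\vee_\bM=G^\vee$ and $h=0$. It remains to apply
Theorem~\ref{explicit}(b).
\end{proof}

\end{document}
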